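\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Card}{Card}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Short arithmetic progressions contain irrational odd zeta values}
\author{Claude}
\date{Autonomous unpublished manuscript}

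\begin{abstract}
Let $d$ be a positive even integer and let $a$ be odd. For all large $s$, we prove that at least $s^{1/(3d)}$ of the values $\zeta(k)$ with $k\equiv a \pmod d$ and $s-s^{1-1/(2d^2)}<k\le s$ are, together with $1$, linearly independent over $\Q$. Thus, within each odd residue class, the gaps between the integers $k$ with $\zeta(k)$ irrational satisfy a bound with a power saving.
\end{abstract}

\maketitle

\section{Introduction}

The values $\zeta(3),\zeta(5),\zeta(7),\ldots$ of the Riemann zeta function are all expected to be irrational. This was proved for $\zeta(3)$ by Ap\'ery \cite{Ap79}, and for $\zeta(5)$ by Fauzan in September 2026 (see \cite{Da26} for a second proof). Rivoal \cite{Ri00} and Ball and Rivoal \cite{BR01} showed that the odd zeta values span an infinite-dimensional vector space over $\Q$. For large $s$, Fischler \cite{Fi21} proved that those up to $\zeta(s)$ span, together with $1$, a space of dimension at least $0.21\sqrt{s/\log s}$. Building on \cite{FSZ19,LY20}, Fischler, Lai, Sprang and Zudilin \cite{FLSZ26} recently proved that at least $2.78\sqrt{s\log\log s/\log s}$ of them are irrational.

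These results count the irrational values, but they say little about where the values lie. There are two basic questions here. Does every odd residue class contain infinitely many $k$ with $\zeta(k)\notin\Q$? How short can an interval be if it is still to contain such a $k$? On the second question there is the following general result.

\begin{theorem}[Zudilin \cite{Zu02}]
For every positive odd integer $b$, at least one of the numbers $\zeta(b+2),\zeta(b+4),\ldots,\zeta(8b-1)$ is irrational.
\end{theorem}

Shorter intervals are known for some small $b$ \cite{Da26}, and Fischler \cite{Fi17} showed that linearly independent values can be chosen far apart from one another. We have found no result in the literature for intervals of length $o(b)$, and none for a residue class such as $1$ modulo $4$. In this paper we impose both restrictions at once.

\begin{theorem}\label{main}
Let $d$ be a positive even integer and let $a$ be odd. If $s$ is sufficiently large in terms of $d$, then at least $s^{1/(3d)}$ of the numbers
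\[ \zeta(k),\qquad k\equiv a \pmod d,\qquad s-s^{1-1/(2d^2)}<k\le s, \]
are, together with $1$, linearly independent over $\Q$. In particular, they are irrational.
\end{theorem}

Theorem \ref{main} follows from a bound in which the length of the interval is a free parameter. Let $\varphi$ denote Euler's function.

\begin{theorem}\label{general}
For every positive even integer $d$ there is a constant $c(d)>0$ such that, for all odd $a$ and all integers $s,h$ with $1\le h\le s/2$,
\[ \dim_\Q\Span_\Q\bigl(\{1\}\cup\{\zeta(k): k\equiv a \ (\mathrm{mod}\ d),\ s-h<k\le s\}\bigr)\ge c(d)\Bigl(\frac hs\Bigr)^{(3d+4)/4}\frac{s^{1/(2\varphi(d))}}{\sqrt{\log s}}. \]
\end{theorem}

Let $k_1<k_2<\cdots$ be the integers $k\ge3$ in the class $a$ modulo $d$ with $\zeta(k)\notin\Q$. Theorem \ref{general} shows that this sequence is infinite and that
\[ k_{j+1}-k_j=O(k_j^{\theta})\qquad\text{for every }\theta>1-\frac{2}{(3d+4)\varphi(d)}. \]
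For $\zeta(5),\zeta(9),\zeta(13),\ldots$, for example, any $\theta>15/16$ is admissible. Taking for $d$ a power of $10$, we also see that $\zeta(k)$ is irrational for infinitely many $k$ with any prescribed leading digits and any prescribed odd block of final digits.

Let us describe the proof. Zudilin \cite{Zu18}, Sprang \cite{Sp18} and Fischler, Sprang and Zudilin \cite{FSZ19} remove unwanted zeta values by combining several dilations. This multiplies $\zeta(k)$ by a sum $\sum_i c_i\lambda_i^k$ with positive integers $\lambda_i$. To remove whole residue classes we take the $\lambda_i$ to be roots of unity, and we give each dilation a variable of its own. Our auxiliary function is therefore a function of $d/2$ variables, which we expand at integer points in the direction $(\lambda_i)$.

As in \cite{Fi21}, the function is not explicit, and the logarithms of its denominators grow with $s$ only like $\log s$. Fischler achieves this by differentiating polylogarithms to high order. Our binomial factor $B$ plays the same role, and Lemma \ref{denominators} is a version of the lemma in \cite[\S3.3]{Fi21}.

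The values $\zeta(k)$ with $k\le s-h$, about which nothing is assumed, remain in the expansions. So the construction gives an integral vector that is very close to a certain space of polynomials, rather than close to zero. We show that such a vector lies exactly in a slightly larger space of polynomials. For this we adapt Joseph's proof of Bernstein's inequality for modules over the Weyl algebra (see \cite[Chapter 9]{Co95}). A zero estimate, which uses a theorem of Philippon \cite{Ph86}, then gives a contradiction.

Sections 2 and 3 introduce the auxiliary functions and bound their denominators. Section 4 treats integral vectors close to polynomials, and Section 5 contains the zero estimate. The two theorems are proved in Section 6.

\section{Auxiliary Functions and Taylor Expansions}

Fix $d$ and $a$. Put $m=d/2$ and $\nu=\varphi(d)$, let $\omega\in\CC$ be a primitive $d$-th root of unity, and let $K=\Q(\omega)$ and $\cO=\Z[\omega]$. The letter $\sigma$ always denotes an embedding of $K$ into $\CC$. Define
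\[ \lambda_i=\omega^{i-1},\qquad c_i=\frac{\lambda_i^{1-a}}{d}\qquad(1\le i\le m),\qquad \lambda=(\lambda_1,\ldots,\lambda_m). \]
Since $\omega^2$ is a primitive $m$-th root of unity, for odd $k$ we have
\begin{equation}\label{filter}
2\sum_{i=1}^m c_i\lambda_i^{k-1}=\begin{cases}1&\text{if }k\equiv a\pmod d,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

The constants $C_1,C_2,C_3$ and all implied constants below depend only on $d$. Given integers $s,h$ with $4d\le h\le s/2$, put
\[ w=\Bigl\lfloor\frac h{4d}\Bigr\rfloor,\qquad L=mw,\qquad E=\Bigl\lceil\frac{18s}{w}\Bigr\rceil,\qquad b=s-h. \]
Then
\begin{equation}\label{parameters}
8L\le h,\qquad s\le EL,\qquad 18\le E\ll s/h.
\end{equation}
Throughout, $n$ is an integer that is sufficiently large in terms of $d,a,s,h$, and
\[ N=En,\qquad T=N+2n,\qquad M=2N+6n. \]
We write $\Omega(X)=\{x\in\Z^m: |x_i|\le X\text{ for all }i\}$.

Consider the meromorphic function
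\[ g(z)=-2\sum_{r=1}^T\frac1r+\sum_{r>T}\Bigl(\frac1{r-z}+\frac1{r+z}-\frac2r\Bigr). \]
Its poles are simple. They lie at the integers greater than $T$, with residue $-1$, and at the integers less than $-T$, with residue $+1$. It satisfies
\begin{equation}\label{difference}
g(z+1)-g(z)=\frac1{T-z}-\frac1{T+1+z}.
\end{equation}
For $t=(t_1,\ldots,t_m)$, let
\[ \Phi_\sigma(t)=\sum_{i=1}^m\sigma(c_i)g(t_i),\qquad Y_\sigma=\sum_{i=1}^m\sigma(\lambda_i)\frac{\partial}{\partial t_i}. \]

\begin{lemma}\label{expansion}
For all $\sigma$ and all $x\in\Omega(N)$, we have $\Phi_\sigma(x+\sigma(\lambda)y)=Z(y)-\sigma(H(x))$ in $\CC[[y]]$, where
\[ Z(y)=\sum_{\substack{k\ge3\\ k\equiv a\ (\mathrm{mod}\ d)}}\zeta(k)y^{k-1},\qquad
H(x)=\sum_{i=1}^m c_i\Bigl(\sum_{r=1}^{T-x_i}\frac1{r-\lambda_iy}+\sum_{r=1}^{T+x_i}\frac1{r+\lambda_iy}\Bigr)\in K[[y]]. \]
\end{lemma}

\begin{proof}
For an integer $u$ with $|u|\le T$ and for $|y|<1$, shifting the summation indices gives
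\[ g(u+y)=\sum_{r\ge1}\Bigl(\frac1{r-y}+\frac1{r+y}-\frac2r\Bigr)-\sum_{r=1}^{T-u}\frac1{r-y}-\sum_{r=1}^{T+u}\frac1{r+y}. \]
The first sum equals $2\sum_{j\ge1}\zeta(2j+1)y^{2j}$. The lemma now follows from \eqref{filter} and its conjugates.
\end{proof}

For a multi-index $\alpha$ write $\binom t\alpha=\prod_i\binom{t_i}{\alpha_i}$. We call a polynomial \emph{admissible} if it is a $\Z$-linear combination of the $\binom t\alpha$ with $0\le\alpha_i<n$. Let $1\le J\le L$. Our auxiliary functions are
\begin{equation}\label{F}
F_\sigma=\sum_{j=0}^{J-1}Y_\sigma^j\bigl(A_jB\Phi_\sigma\bigr),\qquad B(t)=\prod_{i=1}^m\binom{t_i+T}{2T+1},
\end{equation}
where $A_0,\ldots,A_{J-1}$ are admissible and do not depend on $\sigma$. Each $A_jB$ has degree less than $M$ in every variable.

To keep track of Taylor expansions, let $\cX$ be the $K$-vector space of all maps $\Z^m\to K[[y]]$. We identify a polynomial $P\in K[t,y]$ with the element $x\mapsto P(x+\lambda y,y)$ of $\cX$. Thus $t_i$ acts on $\cX$ as multiplication by $x_i+\lambda_iy$. We also let $\partial=d/dy$ act on the values, and we define shifts by $(S^\gamma f)(x)=f(x+\gamma)$ for $\gamma\in\Z^m$. We need two kinds of subspaces of $\cX$:
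\begin{align*}
\cP(b',M')&=\{P\in K[t,y]:\deg_yP<b'\text{ and }\deg_{t_i}P<M'\text{ for all }i\},\\
\cN(X,\ell)&=\{f\in\cX: f(x)\equiv0\bmod y^\ell\text{ for all }x\in\Omega(X)\}.
\end{align*}
The spaces $\cP(b',M')$ are stable under $\partial$ and under shifts.

Later we replace $Z$ by a polynomial $\widetilde Z\in\Q[y]$. Extend $H$ by zero outside $\Omega(N)$ and put
\begin{equation}\label{Ftilde}
\widetilde F=\sum_{j=0}^{J-1}\partial^j\bigl(A_jB\,(\widetilde Z-H)\bigr)\in\cX,\qquad \Theta=Z-\widetilde Z.
\end{equation}
By Lemma \ref{expansion}, for $x\in\Omega(N)$ we have
\begin{equation}\label{comparison}
\sigma\bigl(\widetilde F(x)\bigr)=F_\sigma(x+\sigma(\lambda)y)-\sum_{j=0}^{J-1}\partial^j\Bigl((A_jB)(x+\sigma(\lambda)y)\,\Theta(y)\Bigr).
\end{equation}

\section{Arithmetic of the Taylor Coefficients}

Put
\[ \Delta=\prod_{j=1}^{s}\lcm\bigl(1,2,\ldots,\lfloor 4N/j\rfloor\bigr). \]
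Chebyshev's estimate gives $\log\Delta\ll N\log s$.

\begin{lemma}\label{denominators}
Let $f\in\Q[z]$ be an integer-valued polynomial of degree at most $4N$, and let $u\in\Z$. Then the coefficient of $y^l$ in $\Delta f(u+y)$ is an integer for $0\le l\le s$.
\end{lemma}

\begin{proof}
The polynomial $f(u+y)$ is a $\Z$-linear combination of $1$ and the polynomials
\[ \binom yk=\pm\frac yk\prod_{r=1}^{k-1}\Bigl(1-\frac yr\Bigr),\qquad 1\le k\le4N. \]
So it is enough to show that $r_1\cdots r_l$ divides $\Delta$ whenever $r_1,\ldots,r_l$ are distinct integers in $[1,4N]$. Fix a prime $p$, and order the $r_j$ by decreasing $p$-adic valuation. If a power $p^\kappa$ divides $r_j$, then it divides the $j$ distinct integers $r_1,\ldots,r_j$. Hence $p^\kappa\le4N/j$, and $p^\kappa$ divides the $j$-th factor of $\Delta$.
\end{proof}

For a map $f\colon\Z^m\to\CC[[y]]$, the \emph{principal coefficients} of $f$ are the coefficients of $y^l$ in $f(x)$ with $x\in\Omega(N)$ and $l<s-L$. We denote their largest absolute value by $\|f\|$. We call $f\in\cX$ \emph{integral} if its principal coefficients lie in $\cO$.

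\begin{lemma}\label{integrality}
If $q$ is a positive integer with $q\widetilde Z\in\Z[y]$, then $dq\Delta^{m+1}\widetilde F$ is integral.
\end{lemma}

\begin{proof}
Let $r$ be an integer with $|r|\le T$. The polynomial $\binom{z+T}{2T+1}/(z-r)$ has degree $2T$. It vanishes at all integers in $[-T,T]$ other than $r$, and its value at $r$ is
\[ \pm\frac{(T-r)!\,(T+r)!}{(2T+1)!}=\pm\int_0^1z^{T-r}(1-z)^{T+r}\,dz. \]
The denominator of this number divides $\lcm(1,\ldots,2T+1)$, and hence divides $\Delta$. Therefore $\Delta\binom{z+T}{2T+1}/(z-r)$ is integer-valued.

Now fix $x\in\Omega(N)$ and put $t=x+\lambda y$. Every term of $H(x)$ has the form $\pm c_i/(t_i-r)$ with $r\in\Z$ and $|r|\le T$. It follows that $dq\Delta A_j(t)B(t)(\widetilde Z-H(x))$ is an $\cO[y]$-linear combination of products $f_1(t_1)\cdots f_m(t_m)$, in which each $f_i$ is integer-valued of degree less than $M\le4N$. By Lemma \ref{denominators}, a further factor $\Delta^m$ puts its coefficients of $y^0,\ldots,y^s$ in $\cO$. Finally, we apply $\partial^j$ with $j<L$.
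\end{proof}

We will also use the elementary bound
\begin{equation}\label{binomial}
\Bigl|\binom zk\Bigr|\le\binom{X+k}{k}\le2^{X+k}\qquad(z\in\CC,\ |z|\le X,\ X\in\Z).
\end{equation}

\section{Integral Vectors Close to Polynomials}

Let $\cP_\sigma(b',M')$ be the complex span of $\sigma(\cP(b',M'))$. Put
\begin{equation}\label{W}
W=C_1E^{m+1}N\log s.
\end{equation}

\begin{proposition}\label{rigidity}
The following holds whenever $C_1$ is large enough. Let $v\in\cX$ be integral. Suppose that for every $\sigma$ there is $P_\sigma\in\cP_\sigma(b,M)$ with $\|\sigma(v)-P_\sigma\|\le e^{-W}$. Then
\[ v\in\cP(b+3L,M+3n)+\cN(N-5n,s-4L). \]
\end{proposition}

\begin{proof}
For $r=1,2$, let $\cB_r$ be the $K$-span of the operators
\begin{equation}\label{monomials}
\binom t\alpha y^uS^\gamma\partial^j,\qquad 0\le\alpha_i,\gamma_i<rn,\qquad 0\le u,j<rL.
\end{equation}
For $r=1,2,3$, let
\[ \cU_r=\cP(b+rL,M+rn)+\cN\bigl(N-rn,s-(r+1)L\bigr). \]
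Write $S_i$ for the shift by the $i$-th unit vector. We have
\[ \partial y-y\partial=1,\qquad \partial t_i-t_i\partial=\lambda_i,\qquad S_it_i=(t_i+1)S_i, \]
and all other pairs of these generators commute. Hence $\cB_r$ does not depend on the order of the four factors in \eqref{monomials}, and
\[ \cB_1\cB_1\subset\cB_2,\qquad \cB_1\cU_1\subset\cU_2,\qquad \cB_1\cU_2\subset\cU_3. \]

\medskip
\noindent\emph{Step 1. For $r=1,2$, the dimension $\mu_r$ of $(\cB_rv+\cU_r)/\cU_r$ is less than $Ln^m$.}

Let $\pi(f)$ be the vector of the coefficients of $y^l$ in $f(x)$ with $x\in\Omega(N-rn)$ and $l<s-(r+1)L$. It has at most $s(2N)^m$ entries. If $\cD$ is one of the operators \eqref{monomials}, then $\pi(\cD f)$ depends only on the principal coefficients of $f$.

Choose a basis of $\pi(\cU_r)$ consisting of vectors $\pi\bigl(y^l\binom t\alpha\bigr)$ with $l<b+rL$ and $\alpha_i<M+rn$. Extend it to a basis of $\pi(\cB_rv+\cU_r)$ by $\mu_r$ vectors $\pi(\cD v)$, with each $\cD$ of the form \eqref{monomials}. Multiply all these vectors by $\Delta^m$. By Lemma \ref{denominators}, they become the columns of a matrix over $\cO$. This matrix has a non-zero maximal minor $\delta$.

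Fix $\sigma$, and let $\cD^\sigma$ be the operator obtained from $\cD$ on replacing $\lambda$ by $\sigma(\lambda)$. Then $\cD^\sigma P_\sigma\in\cP_\sigma(b+rL,M+rn)$. So, without changing $\sigma(\delta)$, we may replace each $\sigma(\cD v)$ by $\cD^\sigma(\sigma(v)-P_\sigma)$.

By \eqref{binomial} and Cauchy's inequality on $|y|=1$, the entries of the last $\mu_r$ columns are now at most $\Delta^m2^{6mN}s^{s+1}e^{-W}$ in absolute value. The other entries are at most $\Delta^m2^{6mN}$. As $n$ is large, Hadamard's inequality gives
\[ \log|\sigma(\delta)|\le O\bigl(sN^{m+1}\log s\bigr)-\mu_rW. \]
But $\prod_\sigma|\sigma(\delta)|\ge1$. By \eqref{W} and \eqref{parameters}, we obtain
\[ \mu_r\ll\frac{sN^m}{C_1E^{m+1}}=\frac{sn^m}{C_1E}\le\frac{Ln^m}{C_1}. \]
This proves the assertion when $C_1$ is large.

\medskip
\noindent\emph{Step 2. Some shift of $v$ lies in $\cU_3$.}

Every element of $\cB_1$ induces a linear map
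\[ (\cB_1v+\cU_1)/\cU_1\longrightarrow(\cB_2v+\cU_2)/\cU_2. \]
For $r=1$ there are $L^2n^{2m}>\mu_1\mu_2$ operators \eqref{monomials}. So some linear combination $\cD$ of them, with coefficients not all zero, satisfies $\cD\cB_1v\subset\cU_2$. It follows that
\begin{equation}\label{sandwich}
\cB_1\cD\cB_1v\subset\cU_3.
\end{equation}
We reduce $\cD$ to a shift by four rounds of commutators.
\begin{enumerate}
\item The map $X\mapsto Xy-yX$ replaces $\partial^j$ by $j\partial^{j-1}$. After fewer than $L$ applications we reach an operator $\sum_\gamma f_\gamma(t,y)S^\gamma$ in which the polynomials $f_\gamma$ are not all zero.
\item The map $X\mapsto Xt_i-t_iX$ multiplies $f_\gamma S^\gamma$ by $\gamma_i$. By Lagrange interpolation, a polynomial in these $m$ maps, of degree less than $n$ in each, isolates one term $f_\gamma S^\gamma$ with $f_\gamma\ne0$.
\item The map $X\mapsto S_iX-XS_i$ replaces $f_\gamma$ by its forward difference in $t_i$, and $S^\gamma$ by $S_iS^\gamma$. Let $t^\beta$ be a monomial of largest total degree in $t$ that occurs in $f_\gamma$. Applying the $i$-th map $\beta_i<n$ times for every $i$, we reach $f(y)S^{\gamma+\beta}$ with $f\ne0$ and $\deg f<L$.
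\item The map $X\mapsto\partial X-X\partial$ replaces $f$ by $f'$. After fewer than $L$ applications we reach a non-zero constant multiple of $S^{\gamma+\beta}$.
\end{enumerate}
Expanding the commutators, we see that $S^{\gamma+\beta}$ lies in the span of $\cB_1\cD\cB_1$. By \eqref{sandwich}, $S^{\gamma+\beta}v\in\cU_3$. Since $0\le\gamma_i+\beta_i<2n$, the proposition follows on shifting back.
\end{proof}

\section{Zero Estimates}

In this section we show that the conclusion of Proposition \ref{rigidity} cannot hold for $\widetilde F$. We will use Casorati's criterion. It says that if $\tau$ is an automorphism of a field, then elements $f_1,\ldots,f_\rho$ of that field are linearly independent over the fixed field of $\tau$ if and only if $\det(\tau^rf_j)_{0\le r<\rho,\,1\le j\le\rho}\ne0$.

We begin with polynomials.

\begin{lemma}\label{polynomials}
Let $\ell$ be a positive integer, let $I$ be a set of $N_0$ consecutive integers, and let $M'\ge N_0$. Assume that
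\begin{equation}\label{nearsharp}
(N_0-\ell)w>\ell(M'-N_0+\ell).
\end{equation}
Let $P\in\CC[t,y]$ have degree less than $M'$ in each $t_i$ and less than $\ell-mw$ in $y$. If $P(x+\lambda y,y)\equiv0\bmod y^\ell$ for all $x\in I^m$, then $P=0$.
\end{lemma}

\begin{proof}
We only use the fact that the $\lambda_i$ are non-zero, so we may argue by induction on the number $m$ of variables.

Let $m=1$, and suppose that $P\ne0$. Write $P=\sum_{j=1}^\rho f_j(t)g_j(y)$, where each of the two families is linearly independent over $\CC$. Then $\rho\le\ell-w$, and some $g_j$ vanishes at $0$ to order at most $\ell-w-\rho$. The polynomial $G(t)=\det(f_j(t+r))_{0\le r<\rho,\,1\le j\le\rho}$ is non-zero and has degree at most $\rho M'$.

There are at least $N_0-\ell$ integers $x$ such that $x,\ldots,x+\rho-1\in I$. For each of them, Cramer's rule gives $G(x+\lambda_1y)g_j(y)\equiv0\bmod y^\ell$ for all $j$. So $G$ vanishes at $x$ to order at least $w+\rho$. Hence $(N_0-\ell)(w+\rho)\le\rho M'$, which contradicts \eqref{nearsharp}.

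Now let $m>1$. Send a polynomial $f(t_m,y)$ to the vector $(f(u+\lambda_my,y))_{u\in I}$ in $(\CC[y]/y^\ell)^I$. Let $\mathcal A$ be the image of the polynomials of degree less than $M'$ in $t_m$ and less than $\ell-w-1$ in $y$. For two vectors $r,f\in(\CC[y]/y^\ell)^I$, put $r\cdot f=\sum_{u\in I}r_uf_u$. The coefficient of $y^{\ell-1}$ in $r\cdot f$ defines a non-degenerate bilinear form. Let $\mathcal A^\perp$ be the orthogonal complement of $\mathcal A$ for this form. If $r\in\mathcal A^\perp$, and if $f\in\CC[t_m]$ has degree less than $M'$, then $r\cdot f$ is represented by a polynomial in $y$ of degree at most $w$.

Write $P=\sum_\beta P_\beta(t_m,y)\,t_1^{\beta_1}\cdots t_{m-1}^{\beta_{m-1}}$. For $r\in\mathcal A^\perp$, the polynomial
\[ \sum_\beta(r\cdot P_\beta)\,t_1^{\beta_1}\cdots t_{m-1}^{\beta_{m-1}} \]
has degree less than $\ell-(m-1)w$ in $y$, and it satisfies the vanishing hypothesis on $I^{m-1}$. By induction, $r\cdot P_\beta=0$ for all $\beta$. As this holds for every $r\in\mathcal A^\perp$, the image of $y^jP_\beta$ lies in $\mathcal A$ for every $j\ge0$.

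If $P_\beta\ne0$, choose $j$ so that $y^jP_\beta$ has degree exactly $\ell-w-1$ in $y$. Subtract a polynomial with the same image and of smaller degree in $y$, as in the definition of $\mathcal A$. The difference is non-zero and has image zero, which contradicts the case $m=1$.
\end{proof}

The next lemma is the case of the additive group $\mathbb G_a^\nu$ in Philippon's zero estimate \cite[Th\'eor\`eme 2.1]{Ph86}.

\begin{lemma}[Philippon]\label{philippon}
Let $V$ be a complex vector space of dimension $\nu$, let $\lambda\in V$ be non-zero, and let $\Sigma\subset V$ be a finite set containing $0$. Let $\kappa\ge0$ and $\delta\ge1$ be integers. Suppose that $R$ is a non-zero polynomial function on $V$ of degree at most $\delta$, and that $R(x+\lambda y)\equiv0\bmod y^{\nu\kappa+1}$ whenever $x$ is a sum of $\nu$ elements of $\Sigma$. Then there is a proper subspace $V'$ of $V$ such that
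\[ (\kappa+1)^{\epsilon}\,\Card\bigl((\Sigma+V')/V'\bigr)\le C(\nu)\,\delta^{\nu-\dim V'}, \]
where $\epsilon=0$ if $\lambda\in V'$, and $\epsilon=1$ otherwise.
\end{lemma}

\begin{proposition}\label{zero}
There is a constant $C_2\ge1$ with the following property. Suppose that
\begin{equation}\label{Jcondition}
(C_2JE^m)^\nu\le s,
\end{equation}
and that $A_0,\ldots,A_{J-1}$ are not all zero. Then, for every $\widetilde Z\in\Q[y]$,
\[ \widetilde F\notin\cP(b+3L,M+3n)+\cN(N-5n,s-4L). \]
\end{proposition}

\begin{proof}
We take for $\sigma$ the inclusion of $K$ in $\CC$, and drop it from the notation.

Let $V$ be the smallest subspace of $\CC^m$ that is defined over $\Q$ and contains $\lambda$. Its dimension is $\nu$, because the $\lambda_i$ span $K$ over $\Q$. No coordinate $t_i$ vanishes identically on $V$. No two coordinates are proportional on $V$, because $\lambda_i/\lambda_j\notin\Q$ for $i\ne j$. Fix a basis of the lattice $\Lambda=V\cap\Z^m$, and fix $\eta\in\Lambda$ with all $\eta_i\ne0$. These choices depend only on $d$. Put $(\tau f)(t)=f(t+\eta)$.

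By the Leibniz rule, there are polynomials $U_j\in K[t]$, of degree less than $M$ in each variable, such that
\[ \sum_{j<J}\partial^j(A_jBf)=\sum_{j<J}U_j\,\partial^jf\qquad\text{for all }f. \]
Let $j_0$ be the largest index with $A_{j_0}\ne0$. Then $U_{j_0}=A_{j_0}B$, and $U_j=0$ for $j>j_0$.

Put $\ell=s-4L$, so that $\ell\ge s/2$. Suppose that $\widetilde F-P\in\cN(N-5n,\ell)$ for some $P=\sum_lP_l(t)y^l$ in $\cP(b+3L,M+3n)$. Define the meromorphic function
\[ \Psi=F-P_0=\sum_jU_j\,Y^j\Phi-P_0. \]
By \eqref{comparison},
\begin{equation}\label{vanishing}
\Psi(t)-\sum_jU_j(t)\Theta^{(j)}(y)-\sum_{l\ge1}P_l(t)y^l\equiv0\bmod y^\ell\qquad\bigl(t=x+\lambda y,\ x\in\Omega(N-5n)\bigr).
\end{equation}

Let $\varrho=J(3E)^m$. By \eqref{difference}, the functions $Y^j(\tau^r\Phi-\Phi)$ with $j<J$ and $0\le r\le\varrho$ are rational. They have a common denominator $Q$, which is a product of factors $t_i-u$ with $u\in\Z$. The degrees of $Q$ and of the corresponding numerators are bounded independently of $n$. If a difference operator $\cT=\sum_{r=0}^\varrho G_r(t)\tau^r$ annihilates every $U_j$, then
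\begin{equation}\label{rational}
\cT\Psi=\sum_{r=0}^\varrho G_r\Bigl(\sum_j(\tau^rU_j)\,Y^j(\tau^r\Phi-\Phi)-\tau^rP_0\Bigr).
\end{equation}
So $Q\cT\Psi$ is a polynomial when the $G_r$ are polynomials. The same holds for an operator defined only on a translate of $V$.

\medskip
\noindent\emph{Step 1. The polynomials $P_l$ with $l\ge1$ satisfy a common difference equation of order at most $\varrho$.}

Look for polynomials $G_r$ of degree less than $n$ in each variable such that $\cT U_j=0$ for all $j$. There are $(\varrho+1)n^m$ unknowns and at most $J(M+n)^m\le\varrho n^m$ linear equations. So there is a solution $\cT\ne0$.

Apply $Q\cT$ to \eqref{vanishing}. We find that the polynomial
\[ Q\cT\Psi-\sum_{l\ge1}Q\,(\cT P_l)\,y^l \]
vanishes modulo $y^\ell$ at $t=x+\lambda y$ for all $x\in\Omega(N-6n)$. Its degree in $y$ is less than $b+3L\le\ell-mw$, and its degree in each $t_i$ is less than $M'=M+5n$. Put $N_0=2(N-6n)+1$. Then $M'-N_0=23n-1$ and $(2E-12)w\ge24s$, so \eqref{nearsharp} holds for large $n$. By Lemma \ref{polynomials}, $\cT P_l=0$ for all $l\ge1$.

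\medskip
\noindent\emph{Step 2. On a translate of $V$, the function $\Psi$ satisfies a difference equation that has a basis of polynomial solutions.}

Choose $r$ with $G_r\ne0$. The polynomial $G_rA_{j_0}$ has degree less than $2n$ in each variable, so it is non-zero at some $x_0\in\Omega(n)$. We now restrict all functions to $\Pi=x_0+V$. None of $\cT$, $Q$ and $U_{j_0}$ vanishes identically on $\Pi$.

Among the $U_j$ and the $P_l$ with $l\ge1$, choose a maximal family $f_1,\ldots,f_\rho$ that is linearly independent over the field of $\tau$-invariant rational functions on $\Pi$. Its Casorati determinant is non-zero. Since $\cT$ annihilates the family, we have $1\le\rho\le\varrho$. Define
\[ \cT_1f=\det\bigl(\tau^rf_1,\ldots,\tau^rf_\rho,\tau^rf\bigr)_{0\le r\le\rho}. \]
On $\Pi$, this operator annihilates all the $U_j$ and all the $P_l$ with $l\ge1$. Its coefficients are polynomials of degree at most $3m\varrho N$. By \eqref{rational}, $R=Q\cT_1\Psi$ is a polynomial function on $\Pi$ of degree at most $7m\varrho N$. Since $\lambda\in V$, it follows from \eqref{vanishing} that
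\[ R(x+\lambda y)\equiv0\bmod y^\ell\qquad\bigl(x\in\Pi\cap\Omega(N-6n)\bigr). \]

We claim that $R=0$. Let $\Sigma$ be the set of points of $\Lambda$ whose coordinates in the fixed basis lie in $[0,c_0N]$. Here $c_0\in(0,1)$ depends only on $d$, and is so small that all sums of $\nu$ elements of $\Sigma$ lie in $\Omega(N/2)$. Note that $x_0+\Omega(N/2)\subset\Omega(N-6n)$. If $R\ne0$, we may apply Lemma \ref{philippon} to $R(x_0+\cdot)$ with $\kappa+1=\lceil\ell/\nu\rceil$. Let $V'$ be the resulting subspace, and let $k\ge1$ be its codimension in $V$. We have
\[ \Card\bigl((\Sigma+V')/V'\bigr)\ge(c_0N)^{\nu-\operatorname{rank}(V'\cap\Lambda)}. \]

Suppose first that $\lambda\in V'$. By the minimality of $V$, the subspace $V'$ is not defined over $\Q$, so $\operatorname{rank}(V'\cap\Lambda)<\dim V'$. Then $(c_0N)^{k+1}\ll(7m\varrho N)^k$, which is false for large $n$. Suppose next that $\lambda\notin V'$. Then $s(c_0N)^k\ll(7m\varrho N)^k$, so $s\ll(JE^m)^\nu$. This contradicts \eqref{Jcondition} when $C_2$ is large. Therefore $R=0$, and $\cT_1\Psi=0$ on $\Pi$.

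\medskip
\noindent\emph{Step 3. The poles of $\Psi$ give a contradiction.}

Choose $t^*\in\Pi$ at which $U_{j_0}$ and the Casorati determinant of $f_1,\ldots,f_\rho$ are both non-zero, and such that
\[ t_i^*/\eta_i-t_1^*/\eta_1\notin\Q\qquad(2\le i\le m). \]
This is possible because we exclude only countably many proper subvarieties of $\Pi$. Restrict $\Psi$, $U_{j_0}$ and the $f_j$ to the line $t=t^*+z\eta$, and regard them as functions of $z$.

There are unique meromorphic functions $\pi_1,\ldots,\pi_\rho$ such that
\[ \Psi(z+r)=\sum_{j=1}^\rho\pi_j(z)f_j(z+r)\qquad(0\le r<\rho). \]
Since $\cT_1\Psi=0$, this relation also holds for $r=\rho$. Uniqueness then gives $\pi_j(z+1)=\pi_j(z)$.

For $u\in\Z$, put $z_u=u-t_1^*/\eta_1$, and let $\chi(u)$ be the coefficient of $(z-z_u)^{-j_0-1}$ in the Laurent expansion of $\Psi$ at $z_u$. The $\pi_j$ are periodic and the $f_j$ are polynomials. Hence $\chi$ is a polynomial function of $u\in\Z$.

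On the other hand, at $z=z_u$ we have $t_1=\eta_1u$, and $t_i\notin\Z$ for $i\ge2$. So only the term $c_1U_{j_0}g^{(j_0)}(t_1)$ of $\Psi$ contributes to $\chi(u)$. The residues of $g$ have opposite signs on the two sides of the origin. Thus there is a constant $c'\ne0$ with
\[ \chi(u)=c'U_{j_0}(z_u)\quad(u>T),\qquad \chi(u)=-c'U_{j_0}(z_u)\quad(u<-T). \]
Both equalities must then be polynomial identities, so $U_{j_0}$ vanishes on the whole line. This contradicts the choice of $t^*$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{general}}

We first choose the polynomials $A_j$. Fix $C_1$ large enough for Proposition \ref{rigidity}, and also so large that $e^{W/2}$ exceeds $d\Delta^{m+1}$ and the quantities written $e^{O(N)}$ below.

\begin{lemma}\label{small}
There is a constant $C_3\ge1$ with the following property. Let $D$ be a positive integer, and suppose that
\begin{equation}\label{J}
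J=\bigl\lceil C_3D^2E^{2m+2}\log s\bigr\rceil
\end{equation}
is at most $L$. Then there are admissible polynomials $A_0,\ldots,A_{J-1}$, not all zero, whose coefficients in the basis $\binom t\alpha$ are at most $e^W$ in absolute value, and such that
\[ |F_\sigma(t)|\le e^{-7DW}\qquad\text{for all $\sigma$ and all $t\in\CC^m$ with $\max_i|t_i|\le N+1$.} \]
\end{lemma}

\begin{proof}
For $|z|\le T$ we have
\[ |g(z)|\le2T+\sum_{r>T}\frac{2T^2}{r(r^2-T^2)}\le6T. \]
By \eqref{binomial} and Cauchy's inequality, each of the $Jn^m$ functions $Y_\sigma^j\bigl(\binom t\alpha B\Phi_\sigma\bigr)$ is therefore bounded by $e^{O(N)}$ on the polydisc $\max_i|t_i|\le T-1$. Write
\[ F_\sigma(t)=\sum_\beta f_{\sigma,\beta}\Bigl(\frac{t}{T-1}\Bigr)^\beta. \]
The $f_{\sigma,\beta}$ are linear forms in the $Jn^m$ coefficients of the $A_j$. If these coefficients are bounded by $e^W$, then $|f_{\sigma,\beta}|\le\frac12e^{3W}$.

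Each summand of $\Phi_\sigma$ depends on one variable only. Hence $f_{\sigma,\beta}=0$ if two of the $\beta_i$ are at least $M$. Put $X=\lceil11DEW\rceil$. The real and imaginary parts of the non-zero forms $f_{\sigma,\beta}$ with $\max_i\beta_i<X$ make up at most $2\nu mXM^{m-1}$ real linear forms. The range of each of them can be covered by at most $e^{12DW}$ intervals of length $e^{-8DW}$.

There are at least $e^{WJn^m}$ coefficient vectors with integer entries in $[0,e^W]$. Moreover,
\[ 24\nu mDXM^{m-1}\ll D^2E^{2m+2}n^m\log s, \]
so the left-hand side is less than $Jn^m$ if $C_3$ is large. By the pigeonhole principle, two of these vectors give values in the same intervals. Their difference defines polynomials $A_j$ for which $|f_{\sigma,\beta}|\le2e^{-8DW}$ whenever $\max_i\beta_i<X$.

For large $n$ we have $(N+1)/(T-1)\le e^{-1/E}$, and $\sum_{k\ge0}e^{-k/E}\le E+1$. So, if $\max_i|t_i|\le N+1$, then
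\[ |F_\sigma(t)|\le(E+1)^m\bigl(2e^{-8DW}+me^{3W-X/E}\bigr)\le e^{-7DW}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $D\ge1$ be the dimension in question. If $h<4d$, the asserted lower bound is at most $1$ when $c(d)$ is small. So we may assume that $h\ge4d$. Define $J$ by \eqref{J}. We will show that
\begin{equation}\label{goal}
(C_2JE^m)^\nu>s.
\end{equation}
This gives $D^2E^{3m+2}\log s\gg s^{1/\nu}$, and the theorem follows because $E\ll s/h$.

Suppose that \eqref{goal} is false. Then \eqref{Jcondition} holds, and in particular $J\le s/E\le L$. Take $n$ large, and choose the $A_j$ by Lemma \ref{small}.

Let $\mathcal K$ be the set of integers $k\equiv a\pmod d$ with $s-h<k\le s$. The numbers $\zeta(k)$ with $k\in\mathcal K$ are rational combinations of $1$ and $D-1$ further real numbers, and these combinations do not depend on $n$. Apply Dirichlet's theorem on simultaneous approximation to the $D-1$ numbers. For large $n$, we obtain integers $q$ and $p_k$ with
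\[ 1\le q\le e^{4DW},\qquad |q\zeta(k)-p_k|\le e^{-4W}\quad(k\in\mathcal K). \]
Put $\widetilde Z=\sum_{k\in\mathcal K}(p_k/q)y^{k-1}$, and define $\widetilde F$ by \eqref{Ftilde}. By Lemma \ref{integrality}, $v=dq\Delta^{m+1}\widetilde F$ is integral.

We have
\[ q\Theta\equiv\Theta_0+\varepsilon\bmod y^s,\qquad \varepsilon(y)=\sum_{k\in\mathcal K}(q\zeta(k)-p_k)y^{k-1}, \]
where $\Theta_0$ is a real polynomial of degree less than $b$. Define
\[ P_\sigma(x)=-d\Delta^{m+1}\sum_{j<J}\partial^j\Bigl((A_jB)(x+\sigma(\lambda)y)\,\Theta_0(y)\Bigr). \]
Then $P_\sigma\in\cP_\sigma(b,M)$. By \eqref{comparison}, the principal coefficients of $\sigma(v)-P_\sigma$ are those of
\[ d\Delta^{m+1}\Bigl(qF_\sigma(x+\sigma(\lambda)y)-\sum_{j<J}\partial^j\bigl((A_jB)(x+\sigma(\lambda)y)\,\varepsilon(y)\bigr)\Bigr). \]
We estimate them by Cauchy's inequality on $|y|=1$, using Lemma \ref{small} and \eqref{binomial}. This gives
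\[ \|\sigma(v)-P_\sigma\|\le d\Delta^{m+1}\bigl(e^{-3DW}+e^{O(N)}e^{W}e^{-4W}\bigr)\le e^{-W}. \]
By Proposition \ref{rigidity}, $v$ lies in $\cP(b+3L,M+3n)+\cN(N-5n,s-4L)$, and hence so does $\widetilde F$. This contradicts Proposition \ref{zero} and proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $h=\lfloor s^{1-1/(2d^2)}\rfloor$ in Theorem \ref{general}. Since $d$ is even, $2\varphi(d)\le d$. Hence
\[ \frac1{2\varphi(d)}-\frac{3d+4}{8d^2}\ge\frac1d-\frac5{8d}>\frac1{3d}. \]
So the dimension exceeds $1+s^{1/(3d)}$ when $s$ is large.
\end{proof}

We close with two remarks on the scope of the method.

\begin{remark}
For $d=2$ and $h=\lfloor s/2\rfloor$, Theorem \ref{general} gives the order of magnitude $\sqrt{s/\log s}$ of \cite{Fi21}, using only the values with $k>s/2$. For larger $d$ our exponent $1/(2\varphi(d))$ is smaller. The loss comes from Step 2 in the proof of Proposition \ref{zero}, where the Casorati determinant multiplies the degree by $\varrho$ in all $\varphi(d)$ directions.
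\end{remark}

\begin{remark}
The constant $c(d)$ is effectively computable, because the hypothetical linear relations among the zeta values affect only the choice of $n$. Our exponent for the length of the interval tends to $1$ as $d\to\infty$. We have not obtained an exponent less than $1$ that is valid for all $d$.
\end{remark}

\end{document}
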